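\documentclass[reqno]{amsart}
\usepackage{amssymb,esint}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}{Definition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\e}{\varepsilon}
\newcommand{\fa}{\mathfrak a}
\newcommand{\A}{\mathsf A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Endpoint vorticity bounds for stochastic Navier-Stokes]{Endpoint Vorticity Bounds for Martingale Weak Solutions of $3$-D Stochastic Navier-Stokes Equations}
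\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper, we prove the endpoint $L^{4/3}$ estimate for the vorticity gradient of the $3$-dimensional stochastic Navier-Stokes equations on the torus. It holds for every martingale weak solution of finite energy. The noise may combine a Lipschitz transport part with a non-linear part that only has linear growth in $L^2$. The estimate applies to the solution minus its stochastic convolution, and to the solution itself under the curl condition of Chen and Dong, who obtained the exponents below $4/3$. It is valid at positive times for all $L^2$ data, and up to time zero exactly when the datum lies in $B^{1/2}_{4/3,4/3}$. When the initial vorticity is a measure, we show that the optimal space up to time zero is the Lorentz space $L^{4/3,4}$. For additive noise we find the necessary and sufficient condition on the coefficients.
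\end{abstract}
\maketitle

\section{Introduction}

Weak solutions of the three-dimensional Navier-Stokes equations have been known to exist globally since the works of Leray and Hopf \cite{Ler34,Hop51}. Their energy controls one derivative of the velocity, and much of the regularity theory asks what else it controls. For suitable weak solutions, Caffarelli, Kohn and Nirenberg \cite{CKN82} used it to bound the singular set. For the vorticity $\omega=\curl u$, Constantin \cite{Con90} proved that $\omega\in L^\infty_tL^1_x$ and $\nabla\omega\in L^p_{t,x}$ for all $p<4/3$, provided the initial vorticity is a measure. Lions \cite{Lio96} reached $L^{4/3,\infty}$. A blow-up method along trajectories was developed in \cite{Vas10,CV14,Yan23}, and with this method Vasseur and Yang \cite{VY21} obtained $L^{4/3,q}_{loc}$ for every $q>4/3$. The exponent $4/3$ is the one for which $\iint|\nabla\omega|^p$ scales like the energy.

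In the stochastic setting, martingale weak solutions were constructed in \cite{FG95,MR05}, also for noise depending on $\nabla u$. Suitable solutions with additive noise are studied in \cite{FR02,Rom10}. The closest work to ours is that of Chen and Dong \cite{CD24}, who constructed martingale suitable weak solutions for non-linear noise. Assuming that the initial vorticity is a measure and that the curl of the noise is controlled in $L^2$, they showed that for each given $\delta\in(0,1/2]$ the solution can be constructed so that
\begin{equation}\label{CD}
\operatorname*{ess\,sup}_{t\in[0,T]}\E\|\omega(t)\|_{L^1}+\E\int_0^T\!\!\int_{\T^3}|\nabla\omega|^{\frac4{3+\delta}}\dd x\dd t<\infty .
\end{equation}
We know of no later improvement of \eqref{CD}.

In this paper, we determine exactly when $\delta=0$ is allowed, and we move the supremum in \eqref{CD} inside the expectation. The condition on the curl of the noise is removed altogether once the stochastic convolution is subtracted. The bounds hold for every solution of finite energy, however it was obtained. We also allow transport noise. Such noise has the same order as the viscosity and cannot be eliminated by subtracting an Ornstein-Uhlenbeck process. Moreover, the maximal regularity theory for it in \cite{AV24} requires exponents at least $2$.

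\subsection{Main results}
On $\T^3=\mathbb R^3/\mathbb Z^3$, with the viscosity scaled to $1$, we consider
\begin{equation}\label{SNS}
\mathrm du=\big(\Delta u+\Lambda u-\Pi\dv(u\otimes u)\big)\dd t+\sum_{k\ge1}\Pi\big(L_ku+\varsigma_k(u)\big)\dd B^k_t,\qquad u(0)=u_0\in L^2_\sigma .
\end{equation}
Here $\Pi$ is the Leray projector, the $B^k$ are independent Brownian motions, and the maps $\varsigma_k:L^2\to L^2$ are Borel. Further $L_k=\xi_k\cdot\nabla$, and $\Lambda=\frac12\sum_k\Pi L_k\Pi L_k$ is the Stratonovich correction of the transport part. The equation of \cite{CD24} is the case $\xi_k\equiv0$. We always assume
\begin{align}
&\textit{Lipschitz Transport:}&&\dv\xi_k=0,\qquad \sum_k\kappa_k^2<\infty,\quad \kappa_k:=\|\xi_k\|_{W^{1,\infty}},\label{Lip}\\
&\textit{Linear Growth:}&&\sum_k\|\varsigma_k(y)\|_{L^2}^2\lesssim1+\|y\|_{L^2}^2 .\label{growth}
\end{align}
The following condition, which is implied by the one in \cite{CD24}, is optional:
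\begin{equation}\label{curl}
\sum_k\|\curl\varsigma_k(y)\|_{L^2}^2\lesssim1+\|y\|_{H^1}^2 .
\end{equation}
For example, $\varsigma_k(y)=\phi_ky$ satisfies \eqref{growth} whenever $\sum_k\|\phi_k\|_{L^\infty}^2<\infty$, while \eqref{curl} requires derivatives of the $\phi_k$.

\begin{definition}\label{def}
A martingale weak solution of finite energy consists of a stochastic basis carrying $\{B^k\}$ and an adapted process $u$ with paths in $C([0,T];L^2_{\sigma,w})\cap L^2(0,T;H^1)$, such that \eqref{SNS} holds against smooth test functions and $\E\cE<\infty$, where
\[
\cE:=1+\sup_{t\le T}\|u(t)\|_{L^2}^4+\int_0^T\|\nabla u\|_{L^2}^2\dd t .
\]
\end{definition}

No local or global energy inequality is required. The \emph{stochastic convolution} of $u$ is the solution of the linear problem
\begin{equation}\label{z}
\mathrm dz=(\Delta z+\Lambda z)\dd t+\sum_k\Pi\big(L_kz+\varsigma_k(u)\big)\dd B^k_t,\qquad z(0)=0 .
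\end{equation}
Write $\omega_0=\curl u_0$ and $Q_T=(0,T)\times\T^3$. Our results hold for both of the following choices of $\eta$:
\begin{itemize}
\item[(A)] $\eta=\curl(u-z)$, with no further assumption;
\item[(B)] $\eta=\omega$, provided \eqref{curl} holds.
\end{itemize}

\begin{theorem}\label{T1}
Assume \eqref{Lip} and \eqref{growth}. Let $u$ be any martingale weak solution of finite energy with $u_0\in L^2_\sigma$, and let $\eta$ be as in {\rm(A)} or {\rm(B)}. There is a random variable $\Xi\ge0$ with
\[
\E\,\Xi^r\le C_r\,\E\cE^r\qquad\text{for all }r\in[1,\infty)
\]
such that the following statements hold almost surely.

\smallskip\noindent i) For every interval $I\subset(0,T)$ and every $q\in[4/3,\infty]$, with all norms taken in $L^{4/3,q}(I\times\T^3)$,
\begin{equation}\label{main}
\|\nabla\eta\|\le C_q\big(\|\nabla e^{t\Delta}\omega_0\|+\Xi^{3/4}\big),\qquad
\|\nabla e^{t\Delta}\omega_0\|\le C_q\big(\|\nabla\eta\|+\Xi^{3/4}\big).
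\end{equation}
ii) Suppose that $\omega_0$ is a finite measure. In case {\rm(B)}, and in case {\rm(A)} when $\xi_k\equiv0$,
\begin{equation}\label{L1}
\sup_{t\in[0,T]}\|\eta(t)\|_{var}\le\|\omega_0\|_{var}+\Xi .
\end{equation}
\end{theorem}

Since $L^{4/3,4/3}=L^{4/3}$, the endpoint integrability of $\nabla\eta$ is decided by the heat flow of the datum alone. The next theorem spells this out. Let $\mathcal X$ be the Banach space $\{u_0\in L^2_\sigma:\omega_0\in L^1\}$.

\begin{theorem}\label{T2}
In the setting of Theorem \ref{T1}, the following hold almost surely.

\smallskip\noindent a) For every $t_0\in(0,T)$,
\[
\int_{t_0}^T\!\!\int_{\T^3}|\nabla\eta|^{4/3}\dd x\dd t\lesssim\Xi+t_0^{-1/3}\|u_0\|_{L^2}^{4/3}.
\]
b) If $u_0\in B^{1/2}_{4/3,4/3}$, then $\int_{Q_T}|\nabla\eta|^{4/3}\lesssim\Xi+\|u_0\|^{4/3}_{B^{1/2}_{4/3,4/3}}$. Otherwise this integral is infinite.

\smallskip\noindent c) If $\omega_0$ is a finite measure, then $\|\nabla\eta\|_{L^{4/3,4}(Q_T)}^{4/3}\lesssim\Xi+\big(\|u_0\|_{L^2}\|\omega_0\|_{var}\big)^{2/3}$.

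\smallskip\noindent d) If $u_0$ belongs to a certain dense $G_\delta$ subset of $\mathcal X$, which depends neither on the noise nor on the solution, then $\nabla\eta\notin L^{4/3,q}(Q_T)$ for every $q<4$.
\end{theorem}

We now return to suitable solutions. Suppose that $\xi_k\equiv0$ and that the $\varsigma_k$ are continuous, satisfy \eqref{growth}, and have uniformly small tails:
\begin{equation}\label{tails}
\lim_{N\to\infty}\ \sup_{y\in L^2_\sigma}\ (1+\|y\|_{L^2}^2)^{-1}\sum_{k>N}\|\varsigma_k(y)\|_{L^2}^2=0 .
\end{equation}
For every $u_0\in L^2_\sigma$, \cite[Theorem 1.1]{CD24} then gives a martingale suitable weak solution with weakly continuous paths which belongs to $L^4(\Omega;L^\infty_tL^2_x)\cap L^2(\Omega;L^2_tH^1_x)$. Test its martingale formulation with divergence-free fields and apply the martingale representation theorem \cite[Theorem 8.2]{DZ14}. On an extension of the basis, it becomes a solution in the sense of Definition \ref{def}. Theorems \ref{T1} and \ref{T2} therefore give the following.

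\begin{corollary}\label{cor}
Under these assumptions, if $\omega_0$ is a finite measure, there is a martingale suitable weak solution for which $\eta=\curl(u-z)$ satisfies, for all $t_0\in(0,T)$,
\[
\E\sup_{t\le T}\|\eta(t)\|_{var}+\E\|\nabla\eta\|_{L^{4/3,4}(Q_T)}^{4/3}+\E\int_{t_0}^T\!\!\int_{\T^3}|\nabla\eta|^{4/3}\dd x\dd t<\infty .
\]
One may take $t_0=0$ if and only if $u_0\in B^{1/2}_{4/3,4/3}$. Under \eqref{curl} the same statements hold for $\omega$.
\end{corollary}

As $L^{4/3,4}(Q_T)\subset L^p(Q_T)$ for $p<4/3$, this contains \eqref{CD} for all $\delta$ at once. By Theorem \ref{T2} d), the bound \eqref{CD} with $\delta=0$ is false for generic data in $\mathcal X$, whatever the admissible noise. For additive noise we can also identify the exact condition on the coefficients.

\begin{theorem}\label{T3}
Let $\xi_k\equiv0$, let the $\varsigma_k$ be independent of $u$ with $\sum_k\|\varsigma_k\|_{L^2}^2<\infty$, and let $u$ be a martingale weak solution of finite energy. If $\omega_0$ is a finite measure, then $\sup_{t\le T}\E\|\omega(t)\|_{var}<\infty$. For general $u_0\in L^2_\sigma$,
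\[
\E\int_{Q_T}|\nabla\omega|^{4/3}<\infty\quad\Longleftrightarrow\quad u_0\in B^{1/2}_{4/3,4/3}\ \text{ and }\ (\curl\varsigma_k)_k\in L^{4/3}(\T^3;\ell^2).
\]
If either condition fails, the integral is almost surely infinite.
\end{theorem}

\begin{remark}
Two questions are left open. The optimality statements concern the initial time and the noise, and we do not know whether $4/3$ can be exceeded in Theorem \ref{T2} a). We also do not prove \eqref{L1} when transport noise is present and \eqref{curl} fails.
\end{remark}

\subsection{Notations}
From now on $\|\cdot\|_p$ is the norm of $L^p(\T^3)$. A norm is $+\infty$ on distributions outside its space. The total variation norm $\|\cdot\|_{var}$ equals $\|\cdot\|_1$ on functions. Constants in $\lesssim$ depend only on $T$, on the exponents, and on the constants in \eqref{Lip}--\eqref{curl}.

Functions on $\T^3$ are extended periodically to $\mathbb R^3$. We write $\Gamma_\rho$ for the heat kernel of $\mathbb R^3$, $M$ for the Hardy-Littlewood maximal operator in $x$, and $w^\e=e^{\e\Delta}w$. We often use that $\Gamma_\rho*|w|\le Mw$, that $|\nabla^m\Gamma_\rho|\lesssim\rho^{-m/2}\Gamma_{2\rho}$, and that
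\begin{equation}\label{Poin}
\fint_{B(x,R)}|w-w(x)|\lesssim R\,M\nabla w(x)\qquad\text{for all }R>0
\end{equation}
at every Lebesgue point $x$ of $w\in H^1$. Finally $K=\sup_{t\le T}\|u(t)\|_2^2$.

\subsection{Organization of the Paper}
Section \ref{S2} explains the method and reduces Theorem \ref{T1} to three propositions. Theorems \ref{T2} and \ref{T3} are derived in Section \ref{S3}, and the propositions are proved in Section \ref{S4}. Appendix \ref{App} gives an informal account of where the exponent comes from.

\section{Main Idea and Proof of Theorem \ref{T1}}\label{S2}

\subsection{Main ideas and propositions}
We measure $\nabla\eta$ through the truncated square function
\[
S_\e[w](x)=\Big(\int_\e^\infty|\Delta e^{\theta\Delta}w(x)|^2\dd\theta\Big)^{1/2},\qquad 0<\e<1,
\]
and follow all the scales $\theta\ge\e$ along one and the same random trajectory. The viscosity then acts as a translation in $\theta$. The transport noise leaves only commutators, which are square summable over the scales. The non-linearity is bounded, at every scale, by a single integrable function. What remains is an inequality in the time variable alone, Lemma \ref{oneD}.

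Several ingredients come from earlier work. Trajectories of the mollified velocity, combined with the maximal function of $\nabla u$, are central to \cite{Vas10,CV14,VY21}. Integrating maximal functions along measure-preserving flows goes back to \cite{CDL08}. Expressing the non-linearity through velocity increments is the idea of \cite{CET94}, and it appears together with a Duhamel formula in \cite{Hon24}.

The first proposition is a case of stochastic maximal regularity, for which see \cite[Theorem 3.2]{AV24}. We include a proof because it is short in our framework.

\begin{proposition}\label{P1}
Problem \eqref{z} has a unique variational solution, and for $1\le p<\infty$,
\[
\E\int_0^T\|\nabla z\|_2^{2p}\dd t\lesssim\E(1+K)^p .
\]
\end{proposition}

The second is the main estimate.

\begin{proposition}\label{P2}
For each $\e\in(0,1)$ there is a random flow $X_t$ of volume-preserving diffeomorphisms of $\T^3$ such that
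\[
\Xi_\e:=\int_{Q_T}\Big|S_\e[\eta(t)](X_t(a))-S_\e[e^{t\Delta}\omega_0](a)\Big|^{4/3}\dd a\dd t
\]
satisfies $\E\,\Xi_\e^r\lesssim\E\cE^r$ for $1\le r<\infty$, uniformly in $\e$.
\end{proposition}

\begin{proposition}\label{P3}
Under the assumptions of Theorem \ref{T1} ii), the random variable
\[
\Xi'_\e:=\Big(\sup_{t\le T}\|\eta^\e(t)\|_1-\|\omega_0\|_{var}\Big)_+
\]
satisfies $\E(\Xi'_\e)^r\lesssim\E\cE^r$ for $1\le r<\infty$, uniformly in $\e$.
\end{proposition}

\subsection{Endpoint vorticity bounds}
We use the Littlewood-Paley inequality in the following form.

\begin{lemma}[\cite{Ste70}]\label{LP}
For $1<p<\infty$, the map $w\mapsto(\nabla e^{\theta\Delta}w)_{\theta>0}$ is bounded from $L^p(\T^3)$ to $L^p(\T^3;L^2(0,\infty))$. The same holds for $\ell^2$-valued $w$.
\end{lemma}

\begin{proof}[\bf Proof of Theorem \ref{T1}]
Set $\Xi'_\e=0$ when ii) does not apply, and let $\Xi=\liminf_{m\to\infty}(\Xi_{1/m}+\Xi'_{1/m})$. The moment bounds follow from Fatou's lemma. Since $\|\eta(t)\|_{var}\le\liminf_{\e\to0}\|\eta^\e(t)\|_1$, we get \eqref{L1}.

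For i), we start from the identities
\[
\Delta e^{\theta\Delta}w=\dv e^{\theta\Delta}\nabla w,\qquad \nabla w^{2\e}=-2\int_\e^\infty\nabla e^{\theta\Delta}\big(\Delta e^{\theta\Delta}w\big)\dd\theta .
\]
The operator in Lemma \ref{LP} and its adjoint are bounded on $L^p(I\times\T^3)$ for all $1<p<\infty$. By real interpolation they are bounded on Lorentz spaces. Hence, in $L^{4/3,q}(I\times\T^3)$,
\begin{equation}\label{LPL}
\|\nabla w^{2\e}\|\lesssim\|S_\e[w]\|\lesssim\|\nabla w\| .
\end{equation}
The map $(t,a)\mapsto(t,X_t(a))$ preserves the measure of $I\times\T^3$, so it preserves Lorentz norms. Also $L^{4/3}\subset L^{4/3,q}$ for $q\ge4/3$. Therefore
\[
\|\nabla\eta^{2\e}\|\lesssim\|S_\e[\eta]\|\lesssim\|S_\e[e^{t\Delta}\omega_0]\|+\Xi_\e^{3/4}\lesssim\|\nabla e^{t\Delta}\omega_0\|+\Xi_\e^{3/4},
\]
and the same chain holds with $\eta$ and $e^{t\Delta}\omega_0$ exchanged. The space $L^{4/3,q}$ is the dual of $L^{4,q'}$, so its dual norm is lower semicontinuous under convergence of distributions. Letting $\e\to0$ along a subsequence that realizes $\Xi$ gives \eqref{main}.
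\end{proof}

\section{Proof of Theorem \ref{T2} and Theorem \ref{T3}}\label{S3}

\subsection{Dependence on the initial data}
\begin{proof}[\bf Proof of Theorem \ref{T2}]
By \eqref{main} it suffices to study $W(t)=e^{t\Delta}\omega_0$.

Statement a) follows from $\|\nabla W(t)\|_2\lesssim t^{-1}\|u_0\|_2$. For b), the Calder\'on-Zygmund inequality and $\dv u_0=0$ show that $\|\nabla W(t)\|_{4/3}$ is comparable to $\|\Delta e^{t\Delta}u_0\|_{4/3}$. Moreover,
\[
\|u_0\|_{4/3}+\Big(\int_0^T\|\Delta e^{t\Delta}u_0\|_{4/3}^{4/3}\dd t\Big)^{3/4}
\]
is an equivalent norm of $B^{1/2}_{4/3,4/3}$, by the semigroup characterization of Besov spaces \cite{Tri78}.

For c), put
\[
F_1(t,x)=M[W(t/2)](x),\qquad F_2(t,x)=\sup_{R\ge\sqrt t}R^{-5}|\omega_0|(B(x,R)).
\]
The kernel bounds give $|\nabla W|\lesssim t^{-1/2}F_1$ and $|\nabla W|\lesssim t^{-1/2}\Gamma_{2t}*|\omega_0|\lesssim t^{1/2}F_2$. Hence $|\nabla W|\lesssim F_1^{1/2}F_2^{1/2}$. The energy identity for the heat equation gives $\|F_1\|_{L^2(Q_T)}\lesssim\|u_0\|_2$. The function $F_2$ is dominated by the parabolic maximal function of the measure $\delta_{t=0}\otimes|\omega_0|$, so $\|F_2\|_{L^{1,\infty}(Q_T)}\lesssim\|\omega_0\|_{var}$. Thus $F_1^{1/2}\in L^{4,4}$ and $F_2^{1/2}\in L^{2,\infty}$. H\"older's inequality in Lorentz spaces yields
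\[
\|\nabla W\|_{L^{4/3,4}(Q_T)}\lesssim\|u_0\|_2^{1/2}\|\omega_0\|_{var}^{1/2}.
\]

For d), we use an array of thin vortex filaments. Let $\gamma_s$ be the heat kernel of $\T^2$ and write $x'=(x_1,x_2)$. For a large integer $N$, put $s_N=4^{-N^2}$ and let $u_0^N$ be the mean-zero divergence-free field with vorticity
\[
\omega_0^N=\big(0,\,0,\,\gamma_{s_N}(Nx')-1\big).
\]
These data are bounded in $\mathcal X$, because $\|\omega_0^N\|_1\le2$ and
\[
\|u_0^N\|_2^2\lesssim N^{-2}\sum_{n\in\mathbb Z^2\setminus\{0\}}|n|^{-2}e^{-8\pi^2s_N|n|^2}\lesssim N^{-2}\log(1/s_N)\lesssim1 .
\]
The corresponding heat flow satisfies $|\nabla W^N(t,x)|=N|\nabla\gamma_{s_N+N^2t}|(Nx')$. Let $j_0\le j\le N^2$, with $j_0$ a large fixed number. Consider the set where
\[
4^{-j}\le s_N+N^2t\le2\cdot4^{-j},\qquad 2^{-j}\le\operatorname{dist}(Nx',\mathbb Z^2)\le2^{1-j}.
\]
It has measure $\gtrsim N^{-2}16^{-j}$, and on it $|\nabla W^N|\gtrsim N8^j$. Consequently
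\[
\|\nabla W^N\|^q_{L^{4/3,q}(Q_T)}\gtrsim\sum_{j=j_0}^{N^2}(N8^j)^q\big(N^{-2}16^{-j}\big)^{3q/4}\gtrsim N^{2-q/2},
\]
which is unbounded when $q<4$.

For $4/3\le q<4$, the map $u_0\mapsto\|\nabla e^{t\Delta}\omega_0\|_{L^{4/3,q}(Q_T)}$ is thus a lower semicontinuous $[0,\infty]$-valued seminorm on $\mathcal X$ which is unbounded on the unit ball. Its sublevel sets are closed and have empty interior. By Baire's theorem it is infinite on a dense $G_\delta$ set. Intersect these sets over $q=4-1/m$, $m\in\mathbb N$, and apply the second inequality of \eqref{main}. The remaining values of $q$ follow because Lorentz spaces increase with $q$.
\end{proof}

\subsection{Additive noise}
\begin{proof}[\bf Proof of Theorem \ref{T3}]
Put $\phi_k=\curl\varsigma_k$. Then $\omega=\eta+\zeta$, where $\eta$ is as in (A) and
\[
\zeta(t)=\sum_k\int_0^te^{(t-s)\Delta}\phi_k\dd B^k_s .
\]
By Plancherel's identity, $\E\|\zeta(t)\|_2^2\le\frac12\sum_k\|\varsigma_k\|_2^2$. Together with \eqref{L1}, this proves the first assertion.

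The random matrix $\nabla\zeta^\e(t,x)$ is centered Gaussian. Hence $\E\|\nabla\zeta^\e(t)\|_{4/3}^{4/3}$ is comparable to
\[
\int_{\T^3}\Big(\int_\e^{\e+t}\sum_k|\nabla e^{s\Delta}\phi_k|^2\dd s\Big)^{2/3}\dd x .
\]
If $(\phi_k)\in L^{4/3}(\ell^2)$, Lemma \ref{LP} bounds this uniformly in $\e$ and $t$, so $\E\int_{Q_T}|\nabla\zeta|^{4/3}<\infty$.

Conversely, suppose that $\int_{T/2}^T\|\nabla\zeta\|_{4/3}^{4/3}\dd t$ is finite with positive probability. By Fernique's theorem for measurable seminorms \cite{Fer70}, it has finite expectation. The function $\int_{T/2}^\infty\sum_k|\nabla e^{s\Delta}\phi_k|^2\dd s$ is bounded on $\T^3$. Letting $\e\to0$ above, we therefore obtain
\[
(\nabla e^{s\Delta}\phi_k)_{s,k}\in L^{4/3}\big(\T^3;L^2(0,\infty;\ell^2)\big).
\]
Since $\phi_k^{2\e}=-2\int_\e^\infty\dv e^{s\Delta}(\nabla e^{s\Delta}\phi_k)\dd s$, the dual form of Lemma \ref{LP} gives $(\phi_k)\in L^{4/3}(\ell^2)$.

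So if $(\phi_k)\notin L^{4/3}(\ell^2)$, then almost surely $\nabla\zeta\notin L^{4/3}((T/2,T)\times\T^3)$, whereas $\nabla\eta$ belongs to this space by Theorem \ref{T2} a). If $(\phi_k)\in L^{4/3}(\ell^2)$, the conclusion follows from Theorem \ref{T2} b).
\end{proof}

\section{Proof of Propositions \ref{P1}, \ref{P2} and \ref{P3}}\label{S4}

\subsection{It\^o's formula along the mollified flow}\label{S41}
Both $z$ and $\eta$ will be shown to solve equations of the form
\begin{equation}\label{lin}
\mathrm dy=\Big(\Delta y+\frac12\sum_kL_k^2y+\dv F+f\Big)\dd t+\sum_k(L_ky+h_k)\dd B^k_t .
\end{equation}
Here all processes are progressively measurable, $f\in L^1(0,T;H^{-m})$ for some $m$, and
\[
\beta(t):=\|y(t)\|_2^2+\|F(t)\|_2^2+\sum_k\|h_k(t)\|_2^2
\]
is almost surely integrable. Note that $L_ky=\sum_l\partial_l(\xi_k^ly)\in H^{-1}$. As Lipschitz functions multiply $H^{-1}$, the term $L_k^2y$ is well defined.

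Fix $\e\in(0,1)$, let $b$ be either $0$ or $u$, and put $L_k^\e=\xi_k^\e\cdot\nabla$. Consider
\begin{equation}\label{flow}
\mathrm dX_t=b^\e(t,X_t)\dd t-\sum_k\xi_k^\e(X_t)\circ\mathrm dB^k_t,\qquad X_0(a)=a .
\end{equation}
For every $m$ we have $\sum_k\|\xi_k^\e\|_{C^m}^2<\infty$ and $\|b^\e(t)\|_{C^m}\le C(\e,m)\|u(t)\|_2$. After localization in $\|u\|_2$, the theory of stochastic flows \cite[Chapter 4]{Kun90} shows that $X_t$ is a flow of smooth diffeomorphisms. Its Jacobian equals $1$, because all the fields are divergence-free.

For $n\in\{0,1\}$ and $\rho\ge\e$, define $P_\rho=\Delta^ne^{\rho\Delta}$ and
\begin{align*}
\cC_k&=P_\rho L_k-L_k^\e P_\rho,\\
H_{k,\rho}&=\cC_ky+P_\rho h_k,\\
V_\rho&=P_\rho\dv F+\sum_k\Big[\frac12(\cC_kL_k-L_k^\e\cC_k)y-L_k^\e P_\rho h_k\Big].
\end{align*}

\begin{lemma}\label{Ito}
Fix $\theta\ge\e$, $t\in(0,T]$ and $a\in\T^3$. Write $X_\sigma=X_\sigma(a)$ and $\rho=\theta+t-\sigma$. Almost surely, for all $s\in[0,t]$,
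\begin{equation}\label{formula}
\begin{aligned}
P_\theta y(t,X_t)=P_{\theta+t-s}\,y(s,X_s)&+\int_s^t\big(b^\e\cdot\nabla P_\rho y+P_\rho f+V_\rho\big)(\sigma,X_\sigma)\dd\sigma\\
&+\sum_k\int_s^tH_{k,\rho}(\sigma,X_\sigma)\dd B^k_\sigma .
\end{aligned}
\end{equation}
\end{lemma}

\begin{proof}
The field $\sigma\mapsto P_{\theta+t-\sigma}y(\sigma)$ is a continuous semimartingale with values in smooth functions, so the It\^o-Wentzell formula \cite[Section 3.3]{Kun90} applies. The derivative in $\rho$ cancels the term $P_\rho\Delta y$. The coefficient of $\mathrm dB^k$ is $P_\rho(L_ky+h_k)-L_k^\e P_\rho y=H_{k,\rho}$. The $k$-th noise contributes to the drift the terms
\[
\tfrac12P_\rho L_k^2y+\tfrac12(L_k^\e)^2P_\rho y-L_k^\e P_\rho(L_ky+h_k),
\]
the last of which is the cross-variation. Their sum is the $k$-th summand of $V_\rho$.
\end{proof}

We next estimate $V$ and $H$. With $p_\rho=\Delta^n\Gamma_\rho$,
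\begin{equation}\label{kernel}
\cC_kw(x)=\int_{\mathbb R^3}\nabla p_\rho(x-x')\cdot\big(\xi_k(x')-\xi_k^\e(x)\big)\,w(x')\dd x',
\end{equation}
and $|\xi_k(x')-\xi_k^\e(x)|\lesssim\kappa_k(|x-x'|+\sqrt\rho)$ because $\rho\ge\e$. Leibniz's rule and $\dv\partial_l\xi_k=0$ give, for each scalar $w\in L^2$,
\begin{equation}\label{swap}
\cC_k\partial_lw=\partial_l\cC_kw+\dv\big((P_\rho w)\,\partial_l\xi_k^\e-P_\rho(w\,\partial_l\xi_k)\big).
\end{equation}

For $j\in\mathbb Z$ let $D_j=(4^{-j-1},4^{-j}]$. Split $w=w_{\le j}+w_{>j}$ sharply at frequency $2^j$, and put
\[
\fa_j[w]=2^{-j}M(\nabla w_{\le j})+2^jM(\nabla\Delta^{-1}w_{>j}).
\]
The maximal theorem and Plancherel's identity give
\begin{equation}\label{asum}
\sum_j\|\fa_j[w]\|_2^2\lesssim\|w\|_2^2 .
\end{equation}
Let $\rho\in D_j$. Suppose that an operator $\mathcal T$ annihilates constants and that its kernel satisfies
\[
|\mathsf k(x,x')|+\sqrt\rho\,|\nabla_{x'}\mathsf k(x,x')|\lesssim\Gamma_{4\rho}(x-x').
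\]
Then
\begin{equation}\label{cancel}
|\mathcal Tw|\lesssim\fa_j[w].
\end{equation}
Indeed, for $w_{\le j}$ we subtract $w_{\le j}(x)$ under the integral and use \eqref{Poin}. For $w_{>j}=\dv\nabla\Delta^{-1}w_{>j}$ we integrate by parts. This is the classical argument for square functions with $\mathcal T1=0$; see \cite{CJ87}.

\begin{lemma}\label{comm}
Let $n=1$. There are functions $c_j(t,x)\ge0$ with $\sum_j\|c_j(t)\|_2^2\lesssim\beta(t)$ such that
\[
\rho^{3/2}|V_\rho|+\rho\Big(\sum_k|H_{k,\rho}|^2\Big)^{1/2}\le c_j\qquad\text{for }\rho\in D_j,\ \rho\ge\e .
\]
\end{lemma}

\begin{proof}
Let $\cC_k^l$ be the operator \eqref{kernel} with $\partial_lp_\rho$ in place of $p_\rho$. Then $\partial_l\cC_k=\cC_k^l-\partial_l\xi_k^\e\cdot\nabla P_\rho$. The bound \eqref{cancel} applies to each of
\[
\rho P_\rho,\qquad\rho^{3/2}\nabla P_\rho,\qquad\kappa_k^{-1}\rho\,\cC_k,\qquad\kappa_k^{-1}\rho^{3/2}\cC_k^l .
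\]
Hence $\rho|\cC_kw|+\rho^{3/2}|\nabla\cC_kw|\lesssim\kappa_k\fa_j[w]$. This controls all the terms of $V_\rho$ and $H_{k,\rho}$ except $\cC_kL_ky$. For that term we apply \eqref{swap} with $w=\xi_k^ly$ and sum over $l$:
\[
\rho^{3/2}|\cC_kL_ky|\lesssim\sum_l\Big(\kappa_k\,\fa_j[\xi_k^ly]+\fa_j[\xi_k^l\,y\otimes\partial_l\xi_k]\Big)=:e_{j,k}.
\]
By \eqref{Lip} and the Cauchy-Schwarz inequality in $k$, we may take $c_j$ to be a constant multiple of
\[
\fa_j[y]+\fa_j[F]+\Big(\sum_k\fa_j[h_k]^2\Big)^{1/2}+\sum_ke_{j,k}.
\]
By \eqref{asum}, the norm of $(e_{j,k})_j$ in $L^2(\T^3;\ell^2)$ is $\lesssim\kappa_k^2\|y\|_2$, which is summable in $k$. The other three terms are bounded directly by \eqref{asum}.
\end{proof}

To integrate such bounds in time, we use the averages $\A_jd(t)=4^j\int_{(t-4^{-j})_+}^td(\sigma)\dd\sigma$.

\begin{lemma}\label{time}
Let $d_j\ge0$ be functions on $(0,T)$, and put $d(\rho,\sigma)=d_j(\sigma)$ for $\rho\in D_j$. With $\rho=\theta+t-\sigma$,
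\begin{align}
\int_0^\infty\Big(\int_0^t\rho^{-3/2}d(\rho,\sigma)\dd\sigma\Big)^2\dd\theta&\lesssim\sum_j\big(\A_jd_j(t)\big)^2,\label{t1}\\
\int_0^\infty\!\!\int_0^t\rho^{-2}d(\rho,\sigma)^2\dd\sigma\dd\theta&\lesssim\sum_j\A_j(d_j^2)(t).\label{t2}
\end{align}
Moreover, in $L^p(0,T)$,
\begin{align}
\Big\|\sum_j\A_jd_j\Big\|&\lesssim\Big\|\sum_jd_j\Big\|&&(1\le p<\infty),\label{t3}\\
\Big\|\Big(\sum_j(\A_jd_j)^2\Big)^{1/2}\Big\|&\lesssim\Big\|\Big(\sum_jd_j^2\Big)^{1/2}\Big\|&&(1<p<\infty).\label{t4}
\end{align}
\end{lemma}

\begin{proof}
If $\theta\in D_i$ and $\rho\in D_j$, then $j\le i$ and $t-\sigma\le4^{-j}$. The left side of \eqref{t1} is therefore $\lesssim\sum_i\big(\sum_{j\le i}2^{j-i}\A_jd_j(t)\big)^2$, and Young's inequality gives \eqref{t1}. For \eqref{t2}, integrate first in $\theta$ and use $\int_{D_j}\rho^{-2}\dd\rho\lesssim4^j$.

Both $\A_j$ and its adjoint are dominated by the maximal operator in $t$. So \eqref{t3} follows by duality from the maximal theorem in $L^{p'}$, and \eqref{t4} is the Fefferman-Stein inequality \cite{FS71}.
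\end{proof}

\subsection{Regularity of the stochastic convolution}
\begin{proof}[\bf Proof of Proposition \ref{P1}]
For divergence-free $y\in H^1$ we have $2\langle\Lambda y,y\rangle+\sum_k\|\Pi L_ky\|_2^2=0$. Hence \eqref{z} is coercive and has a unique variational solution \cite[Chapter 4]{LR15}. It\^o's formula and \eqref{growth} give
\[
\mathrm d\|z\|_2^2+\|\nabla z\|_2^2\dd t\le C(1+K)\dd t+2\sum_k\langle z,\varsigma_k(u)\rangle\dd B^k_t .
\]
The Burkholder-Davis-Gundy (BDG) inequality then yields
\begin{equation}\label{zenergy}
\E\Big(\sup_{t\le T}\|z\|_2^2+\int_0^T\|\nabla z\|_2^2\dd t\Big)^p\lesssim\E(1+K)^p .
\end{equation}

Let $\Pi^\perp=\mathrm{Id}-\Pi$. For divergence-free $y\in L^2$ we have $L_ky-y\cdot\nabla\xi_k=\curl(y\times\xi_k)$, and so $\|\Pi^\perp L_ky\|_2\lesssim\kappa_k\|y\|_2$. Thus $z$ solves \eqref{lin} with
\[
h_k=\Pi\varsigma_k(u)-\Pi^\perp L_kz,\qquad \dv F=-\frac12\sum_{k,l}\partial_l\big(\xi_k^l\,\Pi^\perp L_kz\big),\qquad f=-\frac12\sum_k\Pi^\perp L_k\Pi L_kz .
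\]
Here $\beta\lesssim1+K+\|z\|_2^2$ and $\|f\|_2\lesssim\|\nabla z\|_2$.

Apply \eqref{formula} with $b=0$, $n=1$ and $s=0$, and take the norm in $L^2((\e,\infty)\times\T^3;\mathrm d\theta\dd a)$. Since $X_t$ preserves volume, the squared norm of the left side is $\frac12\|\nabla z^\e(t)\|_2^2$. For $\rho\in D_j$ we have $|P_\rho f|\lesssim\rho^{-3/2}2^{-j}\fa_j[f]$. For any $d\ge0$,
\[
(\A_jd)^2\le\A_j(d^2)\le4^j\int_0^Td^2\dd\sigma .
\]
We estimate the drift by Lemma \ref{comm} and \eqref{t1}. We estimate the stochastic integral by the Hilbert-valued BDG inequality and \eqref{t2}. This gives
\[
\E\|\nabla z^\e(t)\|_2^{2p}\lesssim\E\Big(\int_0^T\|f\|_2^2\dd\sigma\Big)^p+\E\Big(\sum_j\A_j\big(\|c_j\|_2^2\big)(t)\Big)^p .
\]
Integrate in $t$, use \eqref{t3} and \eqref{zenergy}, and let $\e\to0$.
\end{proof}

\subsection{Comparison with the heat flow}\label{S43}
The following inequality is the source of the endpoint exponent.

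\begin{lemma}\label{oneD}
Let $0\le g\in L^2(0,T)$ and $m(\sigma,t)=\int_\sigma^tg^2$. Define
\[
J_t=\{\sigma\in[0,t):(t-\sigma)\,m(\sigma,t)\le1\},\qquad\psi(t)=\int_{J_t}(t-\sigma)^{-1/2}g(\sigma)^2\dd\sigma .
\]
Then $\int_0^T\psi^{4/3}\dd t\le8\,m(0,T)$. Moreover, if $t\,m(0,t)>1$, then $(t-s)^{-1/2}g(s)\le2\psi(t)$ for all $s$ in a subset of $J_t$ of positive measure.
\end{lemma}

\begin{proof}
The set $J_t$ is an interval $[t-\tau,t)$ with $\tau\,m(t-\tau,t)\le1$, and equality holds if $t\,m(0,t)>1$. We have
\[
\int_{J_t}m(\sigma,t)^{-1/2}g^2\dd\sigma=2\,m(t-\tau,t)^{1/2}\le2\tau^{-1/2}.
\]
By H\"older's inequality and $t-\sigma\le\tau$,
\begin{align*}
\psi(t)^{4/3}&\le(2\tau^{-1/2})^{1/3}\int_{J_t}(t-\sigma)^{-2/3}m(\sigma,t)^{1/6}g^2\dd\sigma\\
&\le2^{1/3}\int_{J_t}(t-\sigma)^{-5/6}m(\sigma,t)^{1/6}g^2\dd\sigma .
\end{align*}
For fixed $\sigma$, the times $t$ with $\sigma\in J_t$ form an interval $(\sigma,\sigma+\ell]$, on which $m(\sigma,t)\le1/\ell$. The integral of $(t-\sigma)^{-5/6}m(\sigma,t)^{1/6}$ over this interval is at most $6$. Fubini's theorem gives the first claim, as $6\cdot2^{1/3}<8$.

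If $\tau\,m(t-\tau,t)=1$, the mean of $g^2$ over $[t-\tau,t-\tau/2]$ is at most $2\tau^{-2}$. So $(t-s)^{-1/2}g(s)\le2\tau^{-3/2}$ on a subset of positive measure. Finally $\psi(t)\ge\tau^{-1/2}m(t-\tau,t)=\tau^{-3/2}$.
\end{proof}

\begin{proof}[\bf Proof of Proposition \ref{P2}]
\ \smallskip

\noindent$\bullet$ {\bf I. The vorticity equation.}
Let $v=u-z$ in case (A) and $v=u$ in case (B), so that $\eta=\curl v$ and $\eta(0)=\omega_0$. Put $\zeta=\omega-\eta$ and $\cE'=\cE+\int_0^T\|\zeta\|_2^4\dd t$. Proposition \ref{P1} with $p=2r$ gives
\begin{equation}\label{Eprime}
\E(\cE')^r\lesssim\E\cE^r .
\end{equation}
For $w\in L^2$, the product rule and $\dv\xi_k=0$ give
\[
\curl\Pi L_kw=L_k\curl w+\sum_l\partial_l(\nabla\xi_k^l\times w).
\]
For $w=v$ the last sum equals $h_k^0:=\sum_l\nabla\xi_k^l\times\partial_lv$. We apply the identity to $v$ and to $\Pi L_kv$. It shows that $y=\eta$ solves \eqref{lin} with
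\[
f=-\curl\dv(u\otimes u),\qquad\dv F=\frac12\sum_{k,l}\partial_l\big(\xi_k^lh_k^0+\nabla\xi_k^l\times\Pi L_kv\big),
\]
and with $h_k=h_k^0$ in case (A), or $h_k=h_k^0+\curl\varsigma_k(u)$ in case (B). In both cases
\begin{equation}\label{beta}
\int_0^T\beta\dd t\lesssim\cE' .
\end{equation}

\noindent$\bullet$ {\bf II. The non-linear term.}
Take $b=u$ in \eqref{flow}. Then $b^\e\cdot\nabla P_\rho\eta+P_\rho f=R_\rho+U_\rho$, where
\[
R_\rho=u^\e\cdot\nabla P_\rho\omega-P_\rho\curl\dv(u\otimes u),\qquad U_\rho=-u^\e\cdot\nabla P_\rho\zeta .
\]
Let $G=(M|\nabla u|^{3/2})^{2/3}$, so that $\|G\|_2\lesssim\|\nabla u\|_2$. We claim that for $n\in\{0,1\}$ and a.e.\ $(t,x)$,
\begin{equation}\label{R}
|R_\rho|\lesssim\rho^{-n}G^2\qquad\text{for all }\rho\ge\e .
\end{equation}
Fix $x$ and let $\bar u$ be the constant vector $u^\e(x)$. Since $\dv((u-\bar u)\otimes(u-\bar u))=(u-\bar u)\cdot\nabla u$,
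\[
|R_\rho(x)|=\big|P_\rho\curl\dv\big((u-\bar u)\otimes(u-\bar u)\big)(x)\big|\lesssim\rho^{-n-1}\int_{\mathbb R^3}\Gamma_{2\rho}(x-x')|u(x')-\bar u|^2\dd x' .
\]
By \eqref{Poin}, $|\bar u-u(x)|\lesssim\sqrt\e\,G(x)$, and the mean of $u$ over $B(x,\ell)$ differs from $u(x)$ by $\lesssim\ell\,G(x)$. The Sobolev-Poincar\'e inequality for $W^{1,3/2}\subset L^2$ therefore gives
\[
\fint_{B(x,\ell)}|u-\bar u|^2\lesssim\ell^2G(x)^2\qquad\text{for }\ell\ge\sqrt\e .
\]
Summing over the radii $\ell=2^i\sqrt\rho$, $i\ge0$, against the Gaussian proves \eqref{R}.

\smallskip
\noindent$\bullet$ {\bf III. The terms produced by the noise.}
From now on $n=1$ and $\rho=\theta+t-\sigma$. Define
\begin{align*}
\mathcal L(t,a)^2&=\int_\e^\infty\Big(\int_0^t|U_\rho+V_\rho|(\sigma,X_\sigma(a))\dd\sigma\Big)^2\dd\theta,\\
\mathcal N(t,a)^2&=\int_\e^\infty\sup_{s\le t}\Big|\sum_k\int_0^sH_{k,\rho}(\sigma,X_\sigma(a))\dd B^k_\sigma\Big|^2\dd\theta .
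\end{align*}
The supremum is needed because the starting time $s$ chosen in Step IV is not a stopping time.

By \eqref{cancel} and Lemma \ref{comm}, $|U_\rho+V_\rho|\lesssim\rho^{-3/2}(c_j+Mu\,\fa_j[\zeta])$ for $\rho\in D_j$. We apply \eqref{t1} and \eqref{t4} on each trajectory and integrate in $a$. Since the flow preserves volume, H\"older's inequality and \eqref{asum} give
\begin{equation}\label{Lbound}
\begin{aligned}
\int_{Q_T}\mathcal L^{4/3}&\lesssim\int_{Q_T}\Big(\sum_jc_j^2+(Mu)^2\sum_j\fa_j[\zeta]^2\Big)^{2/3}\\
&\lesssim\int_0^T\big(1+\beta+\|u\|_4^{4/3}\|\zeta\|_2^{4/3}\big)\dd t\lesssim\cE' .
\end{aligned}
\end{equation}
In the last step we used \eqref{beta} and $\|u\|_4^{4/3}\|\zeta\|_2^{4/3}\lesssim\|u\|_{H^1}^2+\|\zeta\|_2^4$.

For $\mathcal N$ we use the lattice BDG inequality \cite[Theorems 1.1 and 4.1]{VYa19}. It states that a jointly measurable family of continuous martingales $N^\lambda$ with $N_0^\lambda=0$, indexed by a $\sigma$-finite measure space, satisfies
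\[
\E\Big(\int\sup_s|N_s^\lambda|^2\dd\lambda\Big)^r\lesssim\E\Big(\int\langle N^\lambda\rangle_T\dd\lambda\Big)^r,\qquad1\le r<\infty .
\]
We take $\lambda=(\theta,t,a)$, with each stochastic integral stopped at $t$. By Lemma \ref{comm}, \eqref{t2} and \eqref{t3}, the integrated quadratic variation is
\[
\lesssim\int_0^T\sum_j\A_j\big(\|c_j\|_2^2\big)\dd t\lesssim\int_0^T\beta\dd t .
\]
Hence
\begin{equation}\label{Nbound}
\E\Big(\int_{Q_T}\mathcal N^2\Big)^r\lesssim\E(\cE')^r .
\end{equation}

\noindent$\bullet$ {\bf IV. The estimate on each trajectory.}
We use jointly measurable versions of the stochastic integrals. By Fubini's theorem, almost surely \eqref{formula} holds for a.e.\ $(\theta,t,a)$ and all $s\le t$. Fix such a sample point and put
\[
g(\sigma,a)=(G+M\eta)(\sigma,X_\sigma(a)),\qquad m_a=\int_0^Tg(\sigma,a)^2\dd\sigma .
\]
As the flow preserves volume,
\begin{equation}\label{mass}
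\int_{\T^3}m_a\dd a\lesssim\int_0^T\big(\|\nabla u\|_2^2+\|\eta\|_2^2\big)\dd\sigma\lesssim\cE' .
\end{equation}
Fix $a$ with $m_a<\infty$, and let $m(\cdot,\cdot)$, $J_t$ and $\psi$ be given by Lemma \ref{oneD} for $g(\cdot,a)$. Write
\[
Y(t)=S_\e[\eta(t)](X_t(a)),\qquad Y_0(t)=S_\e[e^{t\Delta}\omega_0](a).
\]
We take the norm of \eqref{formula} in $L^2((\e,\infty);\mathrm d\theta)$. The norm of $\theta\mapsto(\theta+\tau)^{-1}$ is at most $\tau^{-1/2}$. By \eqref{R} and Minkowski's inequality, whenever $s\in J_t$, the integral of $R_\rho$ over $(s,t)$ has norm $\lesssim\psi(t)$. The other two integrals have norms at most $\mathcal L$ and $2\mathcal N$. There are two cases.

If $t\,m(0,t)\le1$, then $0\in J_t$ and we take $s=0$. The first term on the right of \eqref{formula} has norm exactly $Y_0(t)$. So $|Y-Y_0|\lesssim\psi+\mathcal L+\mathcal N$.

If $t\,m(0,t)>1$, then $t>1/m_a$, and we take $s$ from the second part of Lemma \ref{oneD}. Since $|P_\rho\eta|\lesssim\rho^{-1}M\eta$, the first term has norm $\lesssim(t-s)^{-1/2}g(s,a)\le2\psi(t)$. So $Y\lesssim\psi+\mathcal L+\mathcal N$. Also $|P_\rho\omega_0|\lesssim\rho^{-3/2}Mu_0$, which gives $Y_0(t)\lesssim t^{-1}Mu_0(a)$.

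In both cases,
\[
|Y(t)-Y_0(t)|\lesssim\psi(t)+\mathcal L(t,a)+\mathcal N(t,a)+\mathbf 1_{\{t>1/m_a\}}\,t^{-1}Mu_0(a).
\]
By Lemma \ref{oneD}, $\int_0^T\psi^{4/3}\dd t\le8m_a$. By Young's inequality,
\[
\int_{1/m_a}^\infty\big(t^{-1}Mu_0(a)\big)^{4/3}\dd t=3m_a^{1/3}Mu_0(a)^{4/3}\le m_a+2Mu_0(a)^2 .
\]
Integrating in $a$ and using \eqref{mass} and \eqref{Lbound}, we find $\Xi_\e\lesssim\cE'+\int_{Q_T}\mathcal N^2$. The proposition follows from \eqref{Nbound} and \eqref{Eprime}.
\end{proof}

\subsection{Total variation of the vorticity}
We keep the notation of Subsection \ref{S43} and now take $n=0$. By \eqref{R}, $\|R_\rho\|_1\lesssim\|\nabla u\|_2^2$ for all $\rho\ge\e$.

\begin{proof}[\bf Proof of Proposition \ref{P3}]
Consider first case (A) with $\xi_k\equiv0$. Then $V=H=0$, and \eqref{formula} is the ordinary chain rule, valid pathwise for all $t$ and $a$. Take $\theta=\e$ and $s=0$, and integrate the modulus in $a$. Since $\|U_\rho\|_1\lesssim\rho^{-1/2}\|u\|_2\|\zeta\|_2$,
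\[
\|\eta^\e(t)\|_1-\|\omega_0\|_{var}\lesssim\int_0^T\|\nabla u\|_2^2\dd\sigma+K^{1/2}\int_0^t(t-\sigma)^{-1/2}\|\zeta\|_2\dd\sigma .
\]
By H\"older's inequality the last integral is $\lesssim(\int_0^T\|\zeta\|_2^4)^{1/4}$. So $\Xi'_\e\lesssim\cE'$, and \eqref{Eprime} applies.

In case (B) we use the convexity argument of \cite{Con90,CD24}, applied to $w=\omega^\e$. Fix $\rho=\e$ and write $H_k=H_{k,\e}$. The kernel \eqref{kernel} shows that $\cC_k$ has norm $\lesssim\kappa_k$ on $L^2$. We have
\[
P_\e L_k^2\omega=(L_k^\e)^2w+L_k^\e\cC_k\omega+\cC_kL_k\omega .
\]
By $\dv\xi_k^\e=0$ and \eqref{swap}, the last two terms are divergences of fields with $L^2$ norm $\lesssim\kappa_k^2\|\omega\|_2$. Applying $P_\e$ to \eqref{lin} therefore gives
\[
\mathrm dw=\Big(\Delta w-u^\e\cdot\nabla w+\frac12\sum_k(L_k^\e)^2w+\sum_l\partial_lF'_l+R_\e\Big)\dd t+\sum_k(L_k^\e w+H_k)\dd B^k_t ,
\]
where $\|F'\|_2^2+\sum_k\|H_k\|_2^2\lesssim\beta$.

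Let $\Psi(y)=(1+|y|^2)^{1/2}$, so that $|\nabla\Psi|\le1$ and $0\le\nabla^2\Psi\le\mathrm{Id}$. Write $[y,y']=y^{T}\nabla^2\Psi(w)\,y'$. Apply It\^o's formula to $\int\Psi(w)\dd x$ and integrate by parts. The transport terms integrate to zero, and the terms $[L_k^\e w,L_k^\e w]$ cancel. With $Z_l=F'_l-\sum_k(\xi_k^\e)^lH_k$, we are left with
\begin{align*}
\mathrm d\int_{\T^3}\Psi(w)\dd x={}&\int_{\T^3}\Big(-\sum_l[\partial_lw,\partial_lw+Z_l]+\frac12\sum_k[H_k,H_k]+\nabla\Psi(w)\cdot R_\e\Big)\dd x\dd t\\
&+\sum_k\langle\nabla\Psi(w),H_k\rangle\dd B^k_t .
\end{align*}
Since $-[y,y+Z_l]\le\frac14|Z_l|^2$, the drift is at most $C(\beta+\|\nabla u\|_2^2)$. The martingale has quadratic variation $\lesssim\int_0^T\beta\dd t$. Initially $\int\Psi(\omega_0^\e)\dd x\le1+\|\omega_0\|_{var}$. The BDG inequality, \eqref{beta} and \eqref{Eprime} complete the proof.
\end{proof}

\appendix
\section{Intuitive computation for the endpoint exponent}\label{App}
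This appendix is informal and is not used in the proofs. Take a smooth solution without noise and a trajectory $\dot X=u(t,X)$. Let $g$ be the value along it of a maximal function of $\nabla u$. Differentiating $\nabla e^{(t-\sigma)\Delta}\omega(\sigma,X_\sigma)$ in $\sigma$ gives, for every $s<t$,
\[
|\nabla\omega(t,X_t)|\lesssim(t-s)^{-1/2}g(s)+\int_s^t(t-\sigma)^{-1/2}g(\sigma)^2\dd\sigma .
\]
The two terms balance when $\tau=t-s$ satisfies $\tau\int_s^tg^2=1$. If $g$ is roughly constant on that interval, then $g\approx\tau^{-1}$ and both terms have size $\tau^{-3/2}$. Hence $|\nabla\omega|^{4/3}\lesssim\tau^{-2}\approx g^2$, which is integrable by the energy bound. Lemma \ref{oneD} shows that concentration of $g$ in time does not spoil this count. Subsection \ref{S41} shows that the noise does not spoil it either.

\end{document}
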